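\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,dsfont}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\kk}{\mathds{k}}
\newcommand{\kb}{\overline{\mathds{k}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
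\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Vect}{\mathbf{Vect}}
\newcommand{\SVect}{\mathbf{SVect}}
\newcommand{\Fus}{\mathbf{Fus}}
\newcommand{\Witt}{\mathrm{Witt}}
\newcommand{\sWitt}{\mathrm{sWitt}}
\newcommand{\WW}{\mathcal{W}itt}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\mop}{\mathrm{mop}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sX}{\mathsf{X}}

\title{Witt Groups of Braided Fusion 1-Categories\\ and Quadratic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the conjecture of D\'ecoppet and Sanford that Witt spaces of braided fusion 1-categories satisfy descent, for every symmetric center and over every field $\kk$ of characteristic zero.
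We then show that the fermionic Witt group of $\kk$ is governed by the classical Witt ring of quadratic forms.
When the symmetric center is the 1-category of quaternionic super-vector spaces, every Galois invariant class descends to $\kk$, and the classes that vanish over $\kb$ form the amalgam of $I^2(\kk)/I^5(\kk)$ with $H^4(\kk;\kb^{\times})$.
This doubly categorifies the description of the Brauer--Wall group by Clifford algebras.
As applications, we solve the minimal non-degenerate extension problem for this symmetric center over an arbitrary field, prove a Hasse principle over number fields, and derive the $\ZZ/16$ of time-reversal invariant superconductors from the identity $I^2(\RR)/I^5(\RR)=\ZZ/8$.
\end{abstract}

\section*{Introduction}

Let $\kk$ be a field of characteristic zero with algebraic closure $\kb$ and absolute Galois group $\Gamma$.
The Brauer group of $\kk$ is $H^2(\kk;\kb^{\times})$.
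One categorical level higher, Sanford and Snyder identified the group of Morita invertible fusion 1-categories with $H^3(\kk;\kb^{\times})$ \cite{SS}.
Two levels higher, D\'ecoppet and Sanford embedded $H^4(\kk;\kb^{\times})$ in the Witt group of non-degenerate braided fusion 1-categories over $\kk$ \cite{DS}.

More generally, every symmetric fusion 1-category $\cE$ has a Witt group $\Witt(\cE)$, built from the braided fusion 1-categories with symmetric center $\cE$ \cite{DMNO,DNO}.
By the main results of \cite{DS}, the orbits of the autoequivalences of $\cE$ on $\Witt(\cE)$, for varying $\cE$, classify compact semisimple tensor 2-categories up to Morita equivalence.
That article asks for the structure of these groups.
It proposes as a method the conjecture that the underlying Witt spaces $\WW(\cE)$ commute with homotopy fixed points \cite[Conjecture 5.2.1]{DS}.
Over an algebraically closed field, this statement is announced in \cite{DHJFNPPRY}, where it enters the classification of fusion 2-categories, and the groups $\Witt(\mathbf{Rep}(G))$ are computed in \cite{JFOY}.
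Over $\RR$, the minimal extensions of the two forms of super-vector spaces are determined in \cite{Sa}.

The Brauer group has a super version, the Brauer--Wall group $\mathrm{BW}(\kk)$, which contains more than Galois cohomology with coefficients in $\kb^{\times}$.
Write $W(\kk)$ for the Witt ring of quadratic forms and $I^n(\kk)$ for the powers of its fundamental ideal.
By theorems of Wall and Merkurjev \cite{Wall,Mer}, Clifford algebras identify $\mathrm{BW}(\kk)$ with the amalgam of $W(\kk)/I^3(\kk)$ and $\mathrm{Br}(\kk)$ along $I^2(\kk)/I^3(\kk)$.
For $\kk=\RR$ this gives $\ZZ/8$.
We will show that the same pattern reappears, shifted by two, for braided fusion 1-categories.
The Witt group of \cite{DMNO} was named by analogy with quadratic forms, and it turns out that its fermionic version contains them.

\subsection*{Results}

We first establish the conjecture.

\begin{maintheorem}\label{thm:A}
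Let a finite group $G$ act on a symmetric multifusion 1-category $\cF$ over $\kk$. Then base change is an equivalence $\WW(\cF^G)\simeq\WW(\cF)^{hG}$.
\end{maintheorem}

\noindent The profinite version follows (Remark \ref{rem:profinite}), and so does an exact sequence for $\Witt(\cE)$ for every $\cE$ (Corollary \ref{cor:sequences}).

Our main result evaluates this sequence in the basic fermionic case.
Let $\cQ_{\kk}$ be the form of $\SVect_{\kb}$ whose odd part consists of the modules over the quaternion algebra $(-1,-1)_{\kk}$.
It is $\SVect_{\kk}$ as soon as $-1$ is a sum of two squares in $\kk$.
For $\kk=\RR$ it is the 1-category of quaternionic super-vector spaces.
We write $\sWitt:=\Witt(\SVect_{\kb})$ for the super Witt group of \cite{DNO}, and $\Witt^0(\cQ_{\kk})$ for the kernel of base change to $\kb$.

\begin{maintheorem}\label{thm:B}
For every field $\kk$ of characteristic zero, the sequence
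$$0\rightarrow \Witt^0(\cQ_{\kk})\rightarrow\Witt(\cQ_{\kk})\rightarrow\sWitt^{\Gamma}\rightarrow 0$$
is exact. There is a homomorphism $\mathrm{Cl}$, natural in $\kk$, such that
$$\begin{tikzcd}
I^4(\kk)/I^5(\kk)\cong H^4(\kk;\mu_2)\arrow[r]\arrow[d,hook] & H^4(\kk;\kb^{\times})\arrow[d,hook]\\
I^2(\kk)/I^5(\kk)\arrow[r,"\mathrm{Cl}"] & \Witt^0(\cQ_{\kk})
\end{tikzcd}$$
is a pushout square of abelian groups.
\end{maintheorem}

\noindent For local fields and number fields, $\mathrm{Cl}$ is an isomorphism. Over a number field, Witt equivalence over $\cQ_{\kk}$ satisfies the Hasse principle (Corollary \ref{cor:Hasse}).

The sequence of Theorem \ref{thm:B} need not split, and its exactness on the right depends on the choice of the quaternionic form.
Let $w\in\sWitt$ be the class of the integer spin part of $\cC(\mathfrak{sl}_2,6)$, known in physics as $SO(3)_3$. It has order two and is fixed by complex conjugation.

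\begin{maintheorem}\label{thm:C}
We have $\Witt^0(\cQ_{\RR})\cong\ZZ/8$, and every lift of $w$ to $\Witt(\cQ_{\RR})$ has order $16$.
On the other hand, $\Witt(\SVect_{\RR})\rightarrow\sWitt$ is injective and $w$ is not in its image.
\end{maintheorem}

\noindent Elements of finite order in $\sWitt$ have order at most four \cite{DNO}, so the order $16$ is an arithmetic effect.
It is the algebraic counterpart of the $\ZZ/16$ classification of time-reversal invariant superconductors, which is described by bordism in \cite{KTTW,FH} and whose relation to $SO(3)_3$ was proposed in \cite{FCV}.

Over $\kb$, Johnson-Freyd and Reutter proved that every slightly degenerate braided fusion 1-category has a minimal non-degenerate extension \cite{JFR}.
Over $\kk$ this fails, and quadratic forms measure the failure.

\begin{maintheorem}\label{thm:D}
Let $\cB$ be a braided fusion 1-category with symmetric center $\cQ_{\kk}$.
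There is a class $o_1(\cB)\in H^1(\kk;\ZZ/16)$ and, when it vanishes, a class $o_2(\cB)\in I^2(\kk)/I^4(\kk)$, such that $\cB$ has a minimal non-degenerate extension over $\kk$ if and only if both vanish.
Every element of $I^2(\kk)/I^4(\kk)$ occurs as $o_2(\cB)$.
\end{maintheorem}

\noindent Here $\ZZ/16$ is the Galois module of Witt classes of minimal extensions of $\SVect_{\kb}$.
For finite symmetry groups, related successive obstructions appear in \cite{ABK,BB}.

\vspace{2mm}

Let us describe the proofs.
Theorem \ref{thm:A} is obtained by making a homotopy fixed point strict in two steps.
The first step induces a generator, as in To\"en's work on Azumaya algebras \cite{To}.
The second is a homotopy coherent form of the cocycle killing argument of \cite{D9,DS}, and it uses the indfiniteness of Picard groups proved in \cite{DS}.
Descent turns the Witt spaces into an \'etale sheaf of spectra.
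The cohomology of its $2$-primary torsion part, with all Tate twists, is a module over Milnor--Witt K-theory \cite{Mor,Bac}.
We construct a class over $\QQ$ that is killed by the hyperbolic plane, and we define $\mathrm{Cl}$ as multiplication by this class.
Its existence reduces to a fact about real forms of the toric code.
The Milnor conjectures \cite{Voe,OVV} then show that $\mathrm{Cl}$ accounts for the whole group.

The homomorphism $\mathrm{Cl}$ depends on one choice, made once over $\QQ$, and we do not write down explicit 1-categories representing its values.
For other symmetric centers, our answer is the exact sequence of Corollary \ref{cor:sequences} rather than a closed formula.
The Witt groups over $\kb$ are taken as input throughout.

\section{Preliminaries}

\subsection{Symmetric Fusion 1-Categories}

Our conventions are those of \cite{DS}. All functors are $\kk$-linear, so that Galois actions are included among group actions.
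If a finite group $G$ acts on a multifusion 1-category $\cC$, then $\cC$ is a Morita equivalence between the equivariantization $\cC^G$ and the crossed product $\cC\rtimes G$.
This gives the following standard form of descent (compare \cite[Section 4]{DGNO}).

\begin{Lemma}\label{lem:strict}
Finite semisimple $\cC^G$-module 1-categories are equivalent to $G$-equivariant finite semisimple $\cC$-module 1-categories, through base change and equivariantization.
If $\cC=\cF$ is symmetric, this equivalence is symmetric monoidal.
It then identifies braided, resp.\ central, multifusion 1-categories over $\cF^G$ with those over $\cF$ carrying a compatible action of $G$, and it preserves symmetric centers.
\end{Lemma}

Let $\cE$ be a symmetric fusion 1-category.
The commutative separable algebras in $\cE$ form the opposite of a Galois category, whose profinite fundamental group we denote by $\cG_{\cE}$.
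For an open subgroup $U$, let $\cE_U$ be the 1-category of modules over the corresponding algebra. If $U$ is normal, then $\cE=(\cE_U)^{\cG_{\cE}/U}$.
By Deligne's theorem \cite{De} (see \cite[Lemma 2.3.4]{DS}), for small enough $U$ the 1-category $\cE_U$ is $\Vect_{\KK}$ or $\SVect_{\KK}$ for a finite extension $\KK/\kk$.
The colimit $\cE_{\infty}$ of the $\cE_U$ is therefore $\Vect_{\kb}$ or $\SVect_{\kb}$.
If $End_{\cE}(I)=\kk$, then $\cG_{\cE}$ is an extension of $\Gamma$ by a finite group.

The 2-group of $\kb$-linear symmetric autoequivalences of $\SVect_{\kb}$ is $\mathrm{B}\ZZ/2$, generated by the parity operator.
Its forms are thus the 1-categories $\SVect^{\delta}_{\kk}$ with $\delta\in H^2(\kk;\ZZ/2)$, where $\delta$ is the Brauer class of the odd simple object.
We write $(a)\in H^1(\kk;\ZZ/2)$ for the Kummer class of $a\in\kk^{\times}$ and $\rho:=(-1)$, so that $(a)^2=\rho\,(a)$. With this notation, $\cQ_{\kk}=\SVect^{\rho^2}_{\kk}$.

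\subsection{Witt Spaces}

For a symmetric multifusion 1-category $\cE$, let $\mathbf{BrFus}(\cE)$ be the symmetric monoidal Morita 4-category of braided multifusion 1-categories over $\cE$ \cite{BJS,BJSS}.
It is functorial in $\cE$ through base change \cite{JFS,DHJFNPPRY}, and $\WW(\cE)$ is its spectrum of invertible objects.
We write $\Fus(\cB)$ for the 3-category of morphisms from $\cB$ to the unit $\cE$.
Its objects are the $\cB$-central multifusion 1-categories, and its 1-morphisms from $\cD$ to $\cC$ are the finite semisimple modules over $\cD\boxtimes_{\cB}\cC^{\mop}$.
As in \cite{DS}, $\cZ(\cC,\cB)$ is the centralizer of the image of $\cB$ in $\cZ(\cC)$.
We call $\cC$ \emph{full} if $\cE\rightarrow\cZ(\cC)$ is fully faithful.

We use the following description of invertibility from \cite{DNO,BJSS,DHJFNPPRY} and \cite[Section 3]{DS}. The conditions in it can be tested after base change to $\kb$.

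\begin{enumerate}[label=(W\arabic*)]
\item An object $\cB$ is invertible if and only if it is \emph{non-degenerate over $\cE$}, that is, $\cE\rightarrow\cZ_{(2)}(\cB)$ is an equivalence. We have $\pi_0\WW(\cE)=\Witt(\cE)$.
\item If $\cB$ is invertible, a 1-morphism $\cC:\cB\rightarrow\cB'$ is invertible if and only if $\cC$ is full and $(\cB')^{\rev}\rightarrow\cZ(\cC,\cB)$ is an equivalence.
\end{enumerate}

\noindent Let $\mathrm{Nd}(\cE)$ be the 2-groupoid of non-degenerate braided multifusion 1-categories over $\cE$ and braided equivalences.
By (W2), an equivalence $\cC:\cB\rightarrow\cB'$ determines its target.
Hence the homotopy fiber of $\mathrm{Nd}(\cE)\rightarrow\WW(\cE)$ over $\cB$ is the 3-groupoid of full objects of $\Fus(\cB)$.
Its loop space at $\cC$ is the Picard space $\mathcal{P}ic(\cB')$.
Also, $\Omega^2\WW(\cE)=\mathcal{P}ic(\cE)$.

Over $\kb$, the homotopy groups are as follows.
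$$\renewcommand{\arraystretch}{1.3}\begin{array}{|c|c|c|c|c|c|}
\hline
 & \pi_0&\pi_1&\pi_2&\pi_3&\pi_4\\ \hline
\WW(\Vect_{\kb}) & \Witt(\Vect_{\kb})&0&0&0&\kb^{\times}\\ \hline
\WW(\SVect_{\kb}) & \sWitt&0&\ZZ/2&\ZZ/2&\kb^{\times}\\ \hline
\end{array}$$
In the second row, $\pi_2$ is generated by the Clifford algebra $\mathrm{Cl}_1$ and $\pi_3$ by the odd line.
For $\pi_1$, note that the center of an invertible $\SVect_{\kb}$-central fusion 1-category is the toric code, whose two Lagrangian algebras are exchanged by an autoequivalence fixing the fermion.
The groups $\pi_0$ do not change under extensions of algebraically closed fields \cite{DMNO}.

Multiplication by the Hopf map sends an invertible object $x$ to the symmetry of $x\otimes x$.
This symmetry is $-1$ for the odd line. For $\mathrm{Cl}_1$, it is conjugation by an odd element.
Thus, in $\WW(\SVect_{\kb})$,
\begin{equation}\label{eq:eta}
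\text{the Hopf map acts injectively on } \pi_2 \text{ and on } \pi_3.
\end{equation}

\subsection{Minimal Non-Degenerate Extensions}

Let $End_{\cE}(I)=\kk$, and let $\cB$ be non-degenerate over $\cE$.
A minimal extension of $\cB$ is a braided fusion 1-category $\cM\supseteq\cB$ with symmetric center $\Vect_{\kk}$ in which the centralizer of $\cB$ is $\cE$.

\begin{Lemma}\label{lem:minimal}
The preimage of $[\cB]$ under $\Witt(\Vect_{\kk})\rightarrow\Witt(\cE)$ is the set of classes of minimal extensions of $\cB$.
\end{Lemma}
\begin{proof}
If $\cM$ is a minimal extension, then the centralizer of $\cB$ in $\cZ(\cM)\simeq\cM\boxtimes\cM^{\rev}$ is $\cE\boxtimes\cM^{\rev}$, so $[\cB]=[\cE\boxtimes\cM]$.
Conversely, let $\cC$ be an equivalence from $\cB$ to $\cE\boxtimes\cN$.
By \cite[Lemma 2.2.4]{DS}, we have $\cZ(\cC)\simeq\cM\boxtimes\cN^{\rev}$, where $\cM$ is the centralizer of $\cN^{\rev}$.
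Then $\cM$ is a minimal extension of $\cB$, and $[\cM]=[\cN]$.
\end{proof}

Over $\kb$, there is an exact sequence of Galois modules
\begin{equation}\label{eq:sixteen}
0\rightarrow\ZZ/16\rightarrow\Witt(\Vect_{\kb})\rightarrow\sWitt\rightarrow 0
\end{equation}
by \cite{DNO,JFR}.
The kernel consists of the sixteen minimal extensions of $\SVect_{\kb}$, which are pairwise Witt inequivalent \cite[Appendices A and B]{DGNO}.
For odd $\nu\in\ZZ/16$, they are the Ising 1-categories. These are classified by a primitive sixteenth root of unity and are defined over the field it generates.
For even $\nu$, they are pointed of rank four, and the quadratic form takes the value $\exp(2\pi i\nu/16)$ on both objects outside $\SVect_{\kb}$.
We call the class over $\kb$ of a 1-category over $\kk$ its \emph{geometric class}.

\begin{Lemma}\label{lem:forms}
Consider minimal extensions of $\SVect^{\delta}_{\kk}$ over $\kk$.
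\begin{enumerate}
\item If $\delta\in\{0,\rho^2\}$, every element of $(\ZZ/16)^{\Gamma}$ is the geometric class of one.
\item If $\delta\neq 0$, none has odd geometric class.
\item If $\kk=\RR$ and $\delta=\rho^2$, those of geometric class zero are trivial in $\Witt(\Vect_{\RR})$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) If $\nu$ is invariant, then so is the corresponding 1-category, and the root of unity attached to it above lies in $\kk$.
The 1-category therefore has a split form over $\kk$.
If $\nu\notin\{0,8\}$, then $\sqrt{-1}\in\kk$, so $\delta=0$ and we are done.
If $\nu\in\{0,8\}$, the group of simple objects is $(\ZZ/2)^2$.
Choose a character of it that is non-trivial on the fermion, view it as a tensor automorphism of the identity, and use it to twist the split form by $\delta$.

(2) Let $X$ be the simple object of a form of an Ising 1-category that lies over the non-invertible object, and let $D=End(X)$.
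The base change of $X\otimes_DX^*$ is the sum of the unit and the fermion.
Thus the fermion is defined over $\kk$, and $\delta=0$.

(3) Let $\cM$ be such an extension. It is a real form of the toric code, whose simple objects are $I$, $e$, $m$, and the fermion $e\otimes m$.
Assume first that complex conjugation fixes $e$ and $m$.
Their classes in $\mathrm{Br}(\RR)$ add up to $\delta\neq 0$, so one of them, say $e$, is defined over $\RR$.
Any isomorphism $e\otimes e\cong I$ makes $I\oplus e$ a Lagrangian algebra, as this can be checked over $\CC$. Hence $\cM$ is a Drinfeld center.

Assume now that conjugation exchanges $e$ and $m$.
The tensor automorphisms of the identity then form the regular representation of $\Gamma=\ZZ/2$ over $\mathbb{F}_2$.
Its second cohomology vanishes, so there is at most one real form of this kind.
By the complex Galois case of the classification in \cite{PSS}, the non-degenerate bicharacter on $\ZZ/2$ gives a Tambara--Yamagami 1-category $\cC$ over $\RR$ with trivial component $\Vect_{\CC}(\ZZ/2)$ and Galois non-trivial non-invertible object.
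Its complexification is multifusion, with two diagonal blocks $\Vect_{\CC}(\ZZ/2)$ joined by the invertible bimodule of rank one.
This bimodule exchanges $e$ and $m$.
Thus $\cZ(\cC)$ is a real form of the toric code of the kind under consideration, and $\cM\simeq\cZ(\cC)$.
\end{proof}

\section{Descent for Witt Spaces}

\subsection{First Step:\ Central Multifusion 1-Categories}

Fix an action of a finite group $G$ on a symmetric multifusion 1-category $\cF$.

\begin{Proposition}\label{prop:Fus}
Let $\cB$ be a braided multifusion 1-category over $\cF$ with a compatible action of $G$. Then base change $\Fus(\cB^G)\rightarrow\Fus(\cB)^{hG}$ is an equivalence.
\end{Proposition}
\begin{proof}
The 2-categories of morphisms in $\Fus$ are 2-categories of modules, so the functor is fully faithful by Lemma \ref{lem:strict}.

Let $\mathrm{Str}$ be the 2-groupoid of $\cB$-central multifusion 1-categories and central tensor equivalences.
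The map from $\mathrm{Str}$ to the underlying 3-groupoid of $\Fus(\cB)$ is equivariant.
Its homotopy fiber over $\cC$ is the 2-groupoid of faithful finite semisimple $\cC$-module 1-categories $\cM$, where $\cM$ corresponds to the object $End_{\cC}(\cM)$ of $\mathrm{Str}$.
A homotopy fixed point structure on $\cC$ gives an action of $G$ on the 2-category $\mathbf{Mod}(\cC)$, which restricts to the action on this fiber.
The induced module $\boxplus_{g\in G}\,g\cdot\cC$ is a faithful homotopy fixed point of $\mathbf{Mod}(\cC)$.
Hence every object of $\Fus(\cB)^{hG}$ lifts to $\mathrm{Str}^{hG}$, and it then descends by Lemma \ref{lem:strict}.
\end{proof}

\begin{Corollary}\label{cor:mono}
The map $\WW(\cF^G)\rightarrow\WW(\cF)^{hG}$ is an inclusion of connected components.
\end{Corollary}
\begin{proof}
Both sides are group-like, so it suffices to compare the spaces of paths from an object $\cB^G$ to the unit.
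These are the spaces of invertible morphisms in $\Fus(\cB^G)$ and $\Fus(\cB)^{hG}$ respectively.
By (W2), invertibility can be checked after base change to $\cF$.
\end{proof}

\begin{Lemma}\label{lem:limit}
Let $\cB$ be non-degenerate over $\cF$, and let $N$ be a finite group.
Every diagram $\mathrm{B}N\rightarrow\Fus(\cB)$ has a limit. If the underlying object of the diagram is full, then so is the limit.
\end{Lemma}
\begin{proof}
Apply Proposition \ref{prop:Fus} to the trivial action of $N$.
It shows that the diagram comes from an action of $N$ by central tensor autoequivalences on some $\cC$.
The equivariantization $\cC^N$ is central over $\cB^N=\cB\boxtimes\mathbf{Rep}(N)$, and in particular over $\cB$.
For every $\cD$ in $\Fus(\cB)$, we have
$$\cD\boxtimes_{\cB}(\cC^N)^{\mop}\simeq(\cD\boxtimes_{\cB}\cC^{\mop})^N.$$
By Lemma \ref{lem:strict}, composition with the bimodule $\cC$ is therefore an equivalence $Hom(\cD,\cC^N)\simeq Hom(\cD,\cC)^{hN}$. Thus $\cC^N$ is the limit.

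Suppose that $\cC$ is full, and let $f$ be a morphism of $\cZ(\cC^N)$ between the images of two objects of $\cF$.
Every object of $\cC$ is a summand of one coming from $\cC^N$, so the morphism of $\cC$ underlying $f$ commutes with all half braidings.
It therefore comes from a unique morphism of $\cF$.
\end{proof}

\subsection{Second Step:\ Braided Representatives}

We need the cocycle killing lemma used in \cite[Lemma 4.3.2]{DS}: for $n\geq 3$, every class in $H^n(H;A)$, with $H$ finite and $A$ arbitrary, vanishes on some finite group surjecting onto $H$.
Indeed, $H$ is a quotient of a free profinite group, and such a group has strict cohomological dimension at most two.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put $\cE:=\cF^G$. By Corollary \ref{cor:mono}, we must show that every point $x$ of $\WW(\cF)^{hG}$ comes from $\WW(\cE)$.
The functor $\WW$ takes direct sums to products, so Shapiro's lemma reduces us to the case when $\cF$ is fusion.
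Then $\cF=\cE_V$ and $G=\cG_{\cE}/V$ for an open normal subgroup $V$.
For any smaller open normal subgroup $U$, Corollary \ref{cor:mono} applied to $V/U$ shows that
$$\WW(\cF)^{hG}\rightarrow\WW(\cE_U)^{h(\cG_{\cE}/U)}$$
is an inclusion of components. We are therefore free to shrink $V$.

Let $\cB$ be the object of $\WW(\cF)$ underlying $x$.
The point $x$ defines an action of $G$ on $\Fus(\cB)$. This action preserves the 3-groupoid $\Phi$ of full objects, which is the fiber of $\mathrm{Nd}(\cF)\rightarrow\WW(\cF)$.
It suffices to find a homotopy fixed point in $\Phi$.
Indeed, this gives a point of $\mathrm{Nd}(\cF)^{hG}$ over $x$, and $\mathrm{Nd}(\cF)^{hG}\simeq\mathrm{Nd}(\cE)$ by Lemma \ref{lem:strict}.

Firstly, we find an invariant component of $\Phi$.
All the data involved are defined over finite extensions, so the colimit of the sets $\pi_0\Phi$ as $V$ shrinks is the corresponding set for $\cE_{\infty}$.
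As $\pi_1\WW(\cE_{\infty})=0$, this is the set of equivalence classes of representatives of the Witt class of $\cB$ over $\cE_{\infty}$.
Exactly one of them is completely anisotropic \cite{DMNO,DNO}, and it is therefore fixed by $\cG_{\cE}$.
After shrinking $V$, we obtain a component $\Phi_0$ that is fixed by $G$.

Secondly, we find a fixed point for a larger finite group.
The space $\Phi_0$ is a connected 3-type whose fundamental group is the Picard group of a braided fusion 1-category.
The fundamental group of the homotopy quotient $(\Phi_0)_{hG}$ is an extension of $G$ by this Picard group, so it is indfinite by \cite[Lemma 2.4.2 and Theorem 2.4.3]{DS}.
It thus contains a finite subgroup $H$ surjecting onto $G$.
The obstructions to realizing the inclusion of $H$ by a map $\mathrm{B}H\rightarrow(\Phi_0)_{hG}$ have degrees three and four.
Killing them in turn, we obtain a finite group $\widetilde{G}$, a surjection $\widetilde{G}\rightarrow G$ with kernel $N$, and a point of $\Phi_0^{h\widetilde{G}}$.

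Finally, we regard this point as a $G$-fixed point of $\Fus(\cB)^{hN}$, where $N$ acts trivially on $\Fus(\cB)$.
The constant diagram functor $\Fus(\cB)\rightarrow\Fus(\cB)^{hN}$ is $G$-equivariant, and it has a right adjoint by Lemma \ref{lem:limit}.
As $G$ is a group, the right adjoint is equivariant as well.
It sends our point to a $G$-fixed object of $\Fus(\cB)$, which is full by the same lemma.
\end{proof}

\begin{Remark}\label{rem:profinite}
Let a profinite group $\cG$ act continuously on an extended symmetric multifusion 1-category $\cF$ in the sense of \cite[Section 5.2]{DS}.
By this we mean that $\cF$ is the colimit of its equivariantizations $\cF^U$ under open normal subgroups, and that these are multifusion over $\kk$.
The continuous homotopy fixed points of $\WW(\cF)$ are the colimit of the spaces $\WW(\cF^U)^{h(\cG/U)}$, each of which is $\WW(\cF^{\cG})$ by Theorem \ref{thm:A}.
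This is the profinite form of the conjecture.
\end{Remark}

\subsection{Exact Sequences}

In what follows, a \emph{sheaf} is a sheaf of spectra with finitely many non-zero homotopy sheaves, on the site of finite sets with a continuous action of a profinite group $\cG$.
We write $H^p(\cG;\sX)$ for $\pi_{-p}$ of the global sections of $\sX$, and $H^p(\kk;\sX)$ when $\cG=\Gamma$.
There is a spectral sequence
$$H^{p+i}(\cG;\pi_i\sX)\Rightarrow H^p(\cG;\sX).$$
The image of a class of $H^p(\cG;\tau_{\geq i}\sX)$ in $H^{p+i}(\cG;\pi_i\sX)$ is called its \emph{leading term}. The leading terms are exactly the permanent cycles.

By Theorem \ref{thm:A}, the spaces $\WW(\cE_U)$ satisfy the sheaf condition.
They are therefore the connective covers of the sections of a sheaf $\sW_{\cE}$ on $\cG_{\cE}$ with stalk $\WW(\cE_{\infty})$.
In particular, $\Witt(\cE)=H^0(\cG_{\cE};\sW_{\cE})$.
In the super-Tannakian case, we put $\sS_{\cE}:=\Sigma^{-2}\tau_{\geq 2}\sW_{\cE}$.
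Its homotopy sheaves are $\ZZ/2$, $\ZZ/2$, and $\kb^{\times}$ in degrees $0$, $1$, and $2$.
It is a Galois twisted form of the spectrum representing supercohomology \cite{GJF}.
The fiber sequence $\tau_{\geq 1}\sW_{\cE}\rightarrow\sW_{\cE}\rightarrow\pi_0\sW_{\cE}$ gives the following.

\begin{Corollary}\label{cor:sequences}
Let $\cE$ be a symmetric fusion 1-category with $End_{\cE}(I)=\kk$.
According to whether $\cE$ is Tannakian or not, there is an exact sequence
\begin{gather*}
0\rightarrow H^4(\cG_{\cE};\kb^{\times})\rightarrow\Witt(\cE)\rightarrow\Witt(\Vect_{\kb})^{\Gamma}\rightarrow H^5(\cG_{\cE};\kb^{\times}),\\
0\rightarrow H^2(\cG_{\cE};\sS_{\cE})\rightarrow\Witt(\cE)\rightarrow\sWitt^{\Gamma}\rightarrow H^3(\cG_{\cE};\sS_{\cE}).
\end{gather*}
\end{Corollary}

\section{Quadratic Forms}

From now on $\cE=\SVect^{\delta}_{\kk}$, so that $\cG_{\cE}=\Gamma$, and we write $\sS:=\sS_{\cE}$.
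Let $\sP$ be the fiber of $\sS\rightarrow\sS[1/2]$. Its homotopy sheaves are $\ZZ/2$, $\ZZ/2$, and $\mu_{2^{\infty}}=\QQ_2/\ZZ_2(1)$.
We also put $\sT:=\tau_{\leq 1}\sP=\tau_{\leq 1}\sS$.
The sheaves $\sP$ and $\sT$ are compatible with pullback along field extensions.

\subsection{The Action of Milnor--Witt K-Theory}

The graded ring $K^{MW}_*(\kk)$ is generated by symbols $[a]$ of degree one, for $a\in\kk^{\times}$, and a central element $\eta$ of degree $-1$ \cite{Mor}.
The hyperbolic element $h:=2+\eta[-1]$ is central and satisfies $h[-1]=0$.
We use three known results.

\begin{enumerate}[label=(Q\arabic*)]
\item There is an isomorphism $K_2^{MW}(\kk)/h\cong I^2(\kk)$ that sends $\eta^{n-2}[a_1]\cdots[a_n]$ to $\prod_i(\langle a_i\rangle-1)$ \cite{Mor2,GSZ}. For fixed $n\geq 2$, these products generate $I^n(\kk)$.
\item Sending such a product to $(a_1)\cdots(a_n)$ gives an isomorphism $I^n(\kk)/I^{n+1}(\kk)\cong H^n(\kk;\ZZ/2)$ \cite{Voe,OVV}.
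\item Let $\KK$ be a number field, $A$ a torsion Galois module, and $n\geq 3$. Then $H^n(\KK;A)\cong\bigoplus_{v\ \mathrm{real}}H^n(\RR;A)$ by Tate's theorem \cite[Chapter VIII]{NSW}. The same holds for $A=\overline{\KK}^{\times}$, which is uniquely divisible modulo torsion.
\end{enumerate}

The ring $K^{MW}_*(\kk)$ acts on the motivic sphere spectrum through the maps $[a]:S^0\rightarrow\mathbb{G}_m$ and $\eta:\mathbb{G}_m\rightarrow S^0$ \cite{Mor}.
There is a symmetric monoidal \'etale realization functor from motivic spectra over $\kk$ to $2$-complete hypercomplete \'etale sheaves of spectra \cite{Bac,Bac2}.
It sends $\mathbb{G}_m$ to $\Sigma\mathbb{S}(1)$, where $\mathbb{S}(1)$ is an invertible twisted sphere with $\pi_0=\ZZ_2(1)$.
Sheaves with $2$-primary torsion homotopy can be tensored with $2$-complete ones.
Every such sheaf $\sX$ therefore has twists $\sX(q)$, with $\pi_i(\sX(q))=(\pi_i\sX)(q)$, and natural maps
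$$[a]:\sX\rightarrow\Sigma\sX(1),\qquad\eta:\Sigma\sX(1)\rightarrow\sX.$$
They make $\bigoplus_{p,q}H^p(\kk;\sX(q))$ a module over $K_*^{MW}(\kk)$, compatibly with field extensions.
The symbol $[a]$ raises both $p$ and $q$ by one, and $\eta$ lowers both by one.

On Eilenberg--MacLane sheaves, $[a]$ is the cup product with the Kummer class of $a$. On stalks, $\eta$ is the Hopf map.
By naturality, $[a]$ multiplies leading terms by the Kummer class, whereas $\eta$ moves them from $\pi_i$ to $\pi_{i+1}$.
For $\sP$, statement \eqref{eq:eta} shows that $\eta$ induces the isomorphism from $\pi_0$ to $\pi_1$ and the inclusion of $\pi_1$ in $\pi_2$.

Over $\RR$, the map $[-1]$ realizes to the inclusion of $S^0$ in the sign representation sphere, whose fiber is induced from the trivial subgroup of $\Gamma$.
This has two consequences.

\begin{enumerate}[label=(R\arabic*)]
\item For a $2$-primary torsion module $A$ and $n\geq 1$, multiplication by $[-1]$ is an isomorphism $H^n(\RR;A)\cong H^{n+1}(\RR;A(1))$.
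\item A class in $H^p(\RR;\sX)$ that vanishes over $\CC$ is a multiple of $[-1]$. It is therefore killed by $h$.
\end{enumerate}

\subsection{The First Differential}

The $k$-invariant of $\sT(q)$ is a map of sheaves $\mathrm{H}\ZZ/2\rightarrow\Sigma^2\mathrm{H}\ZZ/2$, that is, an element of degree two in the tensor product of $H^*(\kk;\ZZ/2)$ with the Steenrod algebra.
By \eqref{eq:eta}, it has the form
$$k_q=\Sq^2+\alpha_q\Sq^1+\beta_q,\qquad\alpha_q\in H^1(\kk;\ZZ/2),\quad\beta_q\in H^2(\kk;\ZZ/2).$$
The generator $1\in H^0(\kk;\pi_0)$ is the leading term of a class $t\in H^0(\kk;\sT(q))$ if and only if $\beta_q=0$. In that case,
\begin{equation}\label{eq:double}
2t=\alpha_q\in H^1(\kk;\pi_1)\subseteq H^0(\kk;\sT(q)).
\end{equation}
Indeed, $2t$ is the obstruction to extending $t$ over the Moore spectrum $\mathbb{S}/2$. On the bottom class of $\mathbb{S}/2$, the operation $\Sq^2$ vanishes and $\Sq^1$ gives the top class.

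\begin{Lemma}\label{lem:kinvariant}
The coefficients of $k_q$ are as follows.
$$\renewcommand{\arraystretch}{1.2}\begin{array}{|c|c|c|c|c|}
\hline
q&-2&-1&0&1\\ \hline
\alpha_q&\rho&0&\rho&0\\ \hline
\beta_q&\delta+\rho^2&\delta+\rho^2&\delta&\delta\\ \hline
\end{array}$$
\end{Lemma}
\begin{proof}
Take first $q=0$ and $\delta=0$.
The algebra $\mathrm{Cl}_1$ is defined over $\kk$, so $\beta_0=0$.
Its square is the Clifford algebra of $\langle 1,1\rangle$, whose discriminant is $-1$. Hence $\alpha_0=\rho$ by \eqref{eq:double}.

For general $\delta$, the sheaf $\sT$ is obtained by twisting along the action of $\mathrm{B}\ZZ/2$ by the parity operator.
It is thus pulled back from a family over $\mathrm{B}\Gamma\times K(\ZZ/2,2)$.
The second factor is simply connected, so $\alpha_0$ is unchanged, and $\beta_0=c\,\delta$, where $c\in\ZZ/2$ records the map $\pi_0\rightarrow\pi_1$ induced by the parity operator.
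The parity automorphism of $\mathrm{Cl}_1$ is conjugation by the odd generator, so $c=1$.

Now pass to $\kk(s)$. Naturality of $[s]$ gives $k_{q+1}((s)\,y)=(s)\,k_q(y)$ as operations in $y$.
As $\Sq^1(s)=\rho\,(s)$ and $\Sq^2(s)=0$, the Cartan formula gives
$$k_{q+1}((s)\,y)=(s)\big(\Sq^2y+(\alpha_{q+1}+\rho)\Sq^1y+(\beta_{q+1}+\rho\,\alpha_{q+1})\,y\big).$$
Multiplication by $(s)$ is injective on classes coming from $\kk$, because the residue at $s=0$ is a left inverse.
Hence $\alpha_q=\alpha_{q+1}+\rho$ and $\beta_q=\beta_{q+1}+\rho\,\alpha_{q+1}$, which yields the table.
\end{proof}

In the spectral sequence of $\sP$, the differential $d_2$ leaving the row of $\pi_0$ is $k_0$.
Comparing along $\eta:\Sigma\sP(1)\rightarrow\sP$, we see that the differential $d_2$ leaving the row of $\pi_1$ is $k_1$ followed by the map induced by $\mu_2\subset\mu_{2^{\infty}}$.
The same holds for $\sS$, with $\kb^{\times}$ in place of $\mu_{2^{\infty}}$.

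\subsection{The Clifford Class}

For the remainder of this section, $\delta=\rho^2$. We will use the exact sequence
$$H^{p+2}(\kk;\mu_{2^{\infty}}(q))\xrightarrow{j}H^p(\kk;\sP(q))\rightarrow H^p(\kk;\sT(q))\xrightarrow{\partial}H^{p+3}(\kk;\mu_{2^{\infty}}(q)).$$

\begin{Lemma}\label{lem:real}
The map $j:H^4(\RR;\mu_{2^{\infty}})\rightarrow H^2(\RR;\sP)$ is injective. Equivalently, $\partial$ vanishes on $H^1(\RR;\sT)$.
\end{Lemma}
\begin{proof}
We have $H^4(\RR;\mu_{2^{\infty}})=H^4(\RR;\CC^{\times})$.
By naturality, the composite of $j$ with the map to $\Witt(\cQ_{\RR})$ is the restriction of $\Witt(\Vect_{\RR})\rightarrow\Witt(\cQ_{\RR})$ to the classes that vanish over $\CC$.
An element of its kernel is the class of a minimal extension of $\cQ_{\RR}$ by Lemma \ref{lem:minimal}. It is therefore zero by Lemma \ref{lem:forms}(3).
\end{proof}

\begin{Proposition}\label{prop:kappa}
There are classes $\kappa_1\in H^0(\QQ;\sP(-1))$ and $\kappa_2\in H^0(\QQ;\sP(-2))$ with leading term $1$ such that $h\kappa_2=0$.
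\end{Proposition}
\begin{proof}
By Lemma \ref{lem:kinvariant}, we have $\beta_{-1}=\beta_{-2}=0$. Thus there are classes $t_i\in H^0(\QQ;\sT(-i))$ with leading term $1$, for $i=1,2$.

Over $\RR$, we have $[-1]\partial t_1=\pm\partial([-1]t_1)=0$ by Lemma \ref{lem:real}.
By (R1), $\partial t_1$ vanishes over $\RR$, and by (Q3) it vanishes over $\QQ$.
So $t_1$ lifts to a class $\kappa_1$.

The class $\partial t_2$ lies in $H^3(\QQ;\QQ_2/\ZZ_2(-1))\cong H^3(\RR;\QQ_2/\ZZ_2(-1))$.
This group is zero, because conjugation acts by $-1$ on a divisible group.
So $t_2$ lifts to a class $\kappa$.

It remains to modify $\kappa$ so that it is killed by $h$.
By \eqref{eq:double} and Lemma \ref{lem:kinvariant},
$$h\,t_2=2t_2+\eta[-1]t_2=\alpha_{-2}+\rho=0.$$
Hence $h\kappa=j(y)$ for some $y\in H^2(\QQ;\QQ_2/\ZZ_2(-1))$.
As $h[-1]=0$, we have $j([-1]^2y)=0$.
By Lemma \ref{lem:real} and (R1), the class $y$ therefore vanishes over $\RR$.
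Its Bockstein in $H^3(\QQ;\ZZ/2)$ then vanishes by (Q3), so that $y=2z$ for some $z$.
Now $\eta$ kills the image of $j$, since $\pi_3\sP=0$. Thus $h\,j(z)=2j(z)=h\kappa$, and we may take $\kappa_2:=\kappa-j(z)$.
\end{proof}

We fix $\kappa_1$ and $\kappa_2$, and use the same symbols for their restrictions to any field $\kk$.
Consider the composite
$$K_2^{MW}(\kk)\xrightarrow{\ \cdot\,\kappa_2\ }H^2(\kk;\sP)\rightarrow H^2(\kk;\sS)=\Witt^0(\cQ_{\kk}).$$
It kills the multiples of $h$, so it factors through $I^2(\kk)$ by (Q1).
It also kills $I^5(\kk)$, because $\eta^3$ raises the Postnikov filtration by three and therefore acts by zero.
This defines a homomorphism
$$\mathrm{Cl}:I^2(\kk)/I^5(\kk)\rightarrow\Witt^0(\cQ_{\kk}),$$
which is natural in $\kk$.

\subsection{The Structure of the Witt Group}

\begin{Proposition}\label{prop:pushout}
The square in Theorem \ref{thm:B} is a pushout.
\end{Proposition}
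\begin{proof}
Consider the spectral sequence of $\sS$. The following classes are defined in $\sP$ and have the indicated leading terms.
$$\renewcommand{\arraystretch}{1.25}\begin{array}{|c|c|c|c|}
\hline
\text{class}&p&\text{leading term}&\text{in}\\ \hline
{[a]\kappa_1}&1&(a)&H^1(\kk;\pi_0)\\
\eta[a][b]\kappa_1&1&(a)(b)&H^2(\kk;\pi_1)\\ \hline
{[a][b]\kappa_2}&2&(a)(b)&H^2(\kk;\pi_0)\\
\eta[a][b][c]\kappa_2&2&(a)(b)(c)&H^3(\kk;\pi_1)\\
\eta^2[a][b][c][d]\kappa_2&2&(a)(b)(c)(d)&H^4(\kk;\pi_2)\\ \hline
\end{array}$$
By (Q2), symbols generate $H^*(\kk;\ZZ/2)$.
The first two rows therefore show that no differential arrives in total degree $p=2$, and the next two show that none leaves it.
Hence the Postnikov filtration of $H^2(\kk;\sS)$ has successive quotients
$$H^2(\kk;\ZZ/2),\qquad H^3(\kk;\ZZ/2),\qquad H^4(\kk;\kb^{\times}).$$
By (Q1) and the last three rows, $\mathrm{Cl}$ takes the filtration by the ideals $I^n(\kk)$ to this one.
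It induces the isomorphisms of (Q2) on the first two quotients, and the natural map $H^4(\kk;\mu_2)\rightarrow H^4(\kk;\kb^{\times})$ on the last.
The square thus commutes, its vertical maps are injective, and it induces an isomorphism between their cokernels. Such a square is a pushout.
\end{proof}

The next statement completes the proof of Theorem \ref{thm:B}. Its bosonic half will be needed for Theorem \ref{thm:D}.

\begin{Proposition}\label{prop:surjective}
Base change maps $\Witt(\cQ_{\kk})$ onto $\sWitt^{\Gamma}$, and $\Witt(\Vect_{\kk})$ onto $\Witt(\Vect_{\kb})^{\Gamma}$.
\end{Proposition}
\begin{proof}
Every Witt class over $\kb$ comes from $\overline{\QQ}$, and its stabilizer in $\mathrm{Gal}(\overline{\QQ}/\QQ)$ is open.
If the class is fixed by $\Gamma$, then the fixed field of this stabilizer is a number field $\KK\subseteq\kk$.
It is enough to lift the class over $\KK$.
By Corollary \ref{cor:sequences}, we must show that $H^5(\KK;\overline{\KK}^{\times})$ and $H^3(\KK;\sS)$ vanish.

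The first group is zero by (Q3), as $H^5(\RR;\CC^{\times})=0$.
The remaining contributions to the second are $H^3(\KK;\pi_0)$ and $H^4(\KK;\pi_1)$.
We claim that $d_2$ is injective on both. By (Q3), this can be checked over $\RR$, where $\Sq^i\rho^n=\binom{n}{i}\rho^{n+i}$.
Lemma \ref{lem:kinvariant} gives
$$k_0(\rho^3)=(3+3+1)\rho^5=\rho^5,\qquad k_1(\rho^4)=(6+1)\rho^6=\rho^6.$$
The image of $\rho^6$ in $H^6(\RR;\CC^{\times})$ is non-zero, which proves the claim.
\end{proof}

\section{Applications}

\subsection{The Real Numbers}

Let $\sM$ be the fiber of the map $\sW_{\Vect_{\kk}}\rightarrow\sW_{\cE}$, where $\cE=\SVect_{\kk}^{\delta}$.
By \eqref{eq:sixteen}, its non-zero homotopy sheaves are
$$\pi_0\sM=\ZZ/16,\qquad\pi_1\sM=\pi_0\sS=\ZZ/2,\qquad\pi_2\sM=\pi_1\sS=\ZZ/2.$$
By Lemma \ref{lem:minimal}, an element of $(\ZZ/16)^{\Gamma}$ lifts to $H^0(\kk;\sM)$ if and only if it is the geometric class of a minimal extension of $\cE$.

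\begin{Lemma}\label{lem:etaM}
The Hopf map $\pi_0\sM\rightarrow\pi_1\sM$ is reduction modulo two.
\end{Lemma}
\begin{proof}
This concerns the stalk, a spectrum that does not depend on $\kk$ or $\delta$.
The parity operator defines a self-map $\phi$ of degree one of this spectrum.
Take $\kk=\CC((s))((t))$, which has cohomological dimension two, and $\delta=(s)(t)\neq 0$.
The sheaf $\sM$ is then the twist by $\delta$ of a constant sheaf.
The only obstruction to lifting a generator $\nu\in\pi_0\sM$ to $H^0(\kk;\sM)$ is therefore $d_2(\nu)=\phi(\nu)\,\delta$.
There is no such lift by Lemma \ref{lem:forms}(2), so $\phi(\nu)\neq 0$.
By \eqref{eq:eta}, we get $\phi(\eta\nu)=\eta\,\phi(\nu)\neq 0$, whence $\eta\nu\neq 0$.
\end{proof}

Let $m\in\Witt(\Vect_{\CC})$ be the class of $\cC(\mathfrak{sl}_2,6)$. Its image in $\sWitt$ is $w$ by Lemma \ref{lem:minimal}.
The conformal embedding of $\widehat{\mathfrak{sl}}_{2,6}\oplus\widehat{\mathfrak{sl}}_{2,6}$ in $\widehat{\mathfrak{so}}_{9,1}$ shows that $2m$ is a generator of $\ZZ/16$ \cite[Section 6]{DMNO}.
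The complex conjugate of a unitary braided fusion 1-category is its reverse, so conjugation acts by $-1$ on $m$ and on $\ZZ/16$.
It follows that $w$ is invariant and has order two.
Its image under the connecting map of \eqref{eq:sixteen} is represented by the cocycle $-2m$, whose reduction modulo two is $\rho\in H^1(\RR;\ZZ/2)$.

\begin{Proposition}\label{prop:notwo}
For either value of $\delta$, every lift $x\in\Witt(\SVect^{\delta}_{\RR})$ of $w$ satisfies $2x\neq 0$.
\end{Proposition}
\begin{proof}
Put $\sU:=\tau_{\leq 1}\sM$, and consider the exact sequence
$$H^0(\RR;\sU)\rightarrow H^0(\RR;\ZZ/16)\rightarrow H^2(\RR;\ZZ/2)\rightarrow H^1(\RR;\sU)\rightarrow H^1(\RR;\ZZ/16).$$
The first map is surjective by Lemma \ref{lem:forms}(1), so the third is injective.
Let $y\in H^1(\RR;\sU)$ be the image of $x$ under the connecting homomorphism.
Its leading term reduces to $\rho$ modulo two, by the discussion above.
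By Lemma \ref{lem:etaM}, the class $\eta[-1]y$ is therefore the image of $\rho^2\in H^2(\RR;\ZZ/2)$, and so it is non-zero.
On the other hand, $H^1(\CC;\sU)=\pi_{-1}\sU=0$, so $hy=0$ by (R2).
Hence $2y=-\eta[-1]y\neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We have $W(\RR)=\ZZ$ and $I^n(\RR)=2^n\ZZ$, and $H^4(\RR;\mu_2)\rightarrow H^4(\RR;\CC^{\times})$ is an isomorphism.
By Theorem \ref{thm:B}, $\Witt^0(\cQ_{\RR})\cong 4\ZZ/32\ZZ$, and $w$ has a lift $x$.
Then $2x$ lies in $\Witt^0(\cQ_{\RR})$.
If we had $2x=2z$ with $z\in\Witt^0(\cQ_{\RR})$, then the lift $x-z$ would contradict Proposition \ref{prop:notwo}.
Thus $2x$ generates $\ZZ/8$, and $x$ has order $16$.

Now let $\delta=0$. Lemma \ref{lem:kinvariant} gives
$$k_0(\rho^2)=\rho^4,\qquad k_0(\rho)=\rho^3,\qquad k_1(\rho^2)=\rho^4.$$
Hence $H^2(\RR;\pi_0)$ supports a differential, while $H^3(\RR;\pi_1)$ and $H^4(\RR;\pi_2)$ are hit by differentials.
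It follows that $H^2(\RR;\sS)=0$, so $\Witt(\SVect_{\RR})\rightarrow\sWitt$ is injective.
A lift of $w$ would then have order two, which Proposition \ref{prop:notwo} excludes.
\end{proof}

\subsection{Minimal Extensions over an Arbitrary Field}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $C$ be the cokernel of $\Witt(\Vect_{\kk})\rightarrow\Witt(\cQ_{\kk})$.
By Lemma \ref{lem:minimal}, $\cB$ has a minimal extension if and only if its class in $C$ is zero.
Corollary \ref{cor:sequences} and Proposition \ref{prop:surjective} give a map of short exact sequences
$$\begin{tikzcd}[column sep=small]
0\arrow[r]&H^4(\kk;\kb^{\times})\arrow[r]\arrow[d]&\Witt(\Vect_{\kk})\arrow[r]\arrow[d]&\Witt(\Vect_{\kb})^{\Gamma}\arrow[r]\arrow[d]&0\\
0\arrow[r]&\Witt^0(\cQ_{\kk})\arrow[r]&\Witt(\cQ_{\kk})\arrow[r]&\sWitt^{\Gamma}\arrow[r]&0.
\end{tikzcd}$$
By Theorem \ref{thm:B}, the left vertical map has cokernel $I^2(\kk)/I^4(\kk)$.
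By \eqref{eq:sixteen}, the right vertical map has kernel $(\ZZ/16)^{\Gamma}$, and its cokernel embeds in $H^1(\kk;\ZZ/16)$.
Every element of this kernel lifts to the kernel of the middle map, by Lemmas \ref{lem:minimal} and \ref{lem:forms}(1).
The snake lemma therefore gives an exact sequence
$$0\rightarrow I^2(\kk)/I^4(\kk)\rightarrow C\rightarrow H^1(\kk;\ZZ/16),$$
which defines $o_1$ and $o_2$. Every element of $C$ is the class of some $\cB$.
\end{proof}

\begin{Corollary}
Assume that $\kk$ contains $\overline{\QQ}$.
Every braided fusion 1-category with symmetric center $\SVect_{\kk}$ has a minimal non-degenerate extension over $\kk$ if and only if every quaternion algebra over $\kk$ is split.
\end{Corollary}
\begin{proof}
The group $\Gamma$ acts trivially on \eqref{eq:sixteen}, so $o_1$ always vanishes.
By (Q2), $I^2(\kk)/I^4(\kk)$ is zero if and only if all the symbols $(a)(b)$ vanish.
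\end{proof}

\subsection{Local Fields and Number Fields}

\begin{Corollary}\label{cor:Hasse}
If $\kk$ is a local field or a number field, then $\mathrm{Cl}$ is an isomorphism. In particular,
$$\Witt^0(\cQ_{\QQ_p})\cong\ZZ/2,\qquad\Witt^0(\cQ_{\QQ})\cong\ZZ/8\oplus\bigoplus_{p\ \mathrm{odd}}\ZZ/2.$$
Two braided fusion 1-categories with symmetric center $\cQ_{\kk}$ over a number field are Witt equivalent over $\cQ_{\kk}$ if and only if they are so over every completion of $\kk$.
\end{Corollary}
\begin{proof}
For these fields, $H^4(\kk;\mu_2)\rightarrow H^4(\kk;\kb^{\times})$ is an isomorphism. Indeed, both groups vanish for $p$-adic fields, and the case of number fields reduces to that of $\RR$ by (Q3).
The first claim thus follows from Theorem \ref{thm:B}.
We have $I^2(\QQ_p)\cong\ZZ/2$ and $I^3(\QQ_p)=0$.
The group $I^2(\QQ)$ is the direct sum of $4\ZZ$ and of its torsion subgroup, which is the group of $2$-torsion Brauer classes split over $\RR$. Moreover, $I^5(\QQ)=32\ZZ$. This gives the two formulas.

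Finally, a class that vanishes over every completion lies in $\Witt^0(\cQ_{\kk})$.
The three successive quotients of this group found in Proposition \ref{prop:pushout} inject into the products of their local counterparts.
For the first this is the Albert--Brauer--Hasse--Noether theorem, and for the other two it is (Q3).
Hence the class is zero.
\end{proof}

\end{document}
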